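# The critical contact process on a torus above the upper critical dimension: convergence to the logistic Feller diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spread-out contact process on the torus of side $N$ in dimensions $d>4$, with a large but fixed range. We prove that the scaling window around the critical rate of $\mathbb Z^d$ has width $N^{-d/2}$. Inside the window, with time and mass both measured in units of $N^{d/2}$, the number of infected sites converges on path space to a logistic Feller diffusion. This yields the limit law of the extinction time, the exact asymptotics of its mean, and the limit of the quasi-stationary distribution.

The proof builds on the vertex factor of van der Hofstad and Sakai, which describes how a critical cluster branches. Read backwards in time, the same vertex describes how two clusters merge, so it determines both the noise and the competition term of the diffusion. The main new step is a contraction argument showing that the process forgets everything about its initial state except one number.

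## 1 Introduction and results

### 1.1 Introduction

In the contact process, infected sites recover at rate 1 and infect nearby sites at total rate $\lambda$. On $\mathbb Z^d$ the infection can survive forever when $\lambda$ exceeds a critical value $\lambda_c$ (see [21]). On a finite graph it always dies out, and the phase transition shows in how long this takes. In a box of side $N$, the extinction time is logarithmic in $N$ for $\lambda<\lambda_c$ and exponential in the volume for $\lambda>\lambda_c$ [8, 9, 23]. Much less is known at $\lambda_c$. For $d=1$, Durrett, Schonmann and Tanaka [10] showed that the extinction time lies between $N$ and $N^4$. We know of no earlier limit theorem for the critical extinction time on a Euclidean box or torus, in any dimension.

On the complete graph, the number of infected sites is a birth and death chain. Its critical scaling limit is the logistic Feller diffusion [7], and its extinction time is well understood [6, 12]. Field-theoretic arguments predict the same behaviour on a torus above four dimensions [19, 22]. We prove this prediction for the sufficiently spread-out model. For the corresponding comparison between percolation on a high-dimensional torus and on the complete graph, see [2, 3, 13, 17].

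Our starting point is the work of van der Hofstad and Sakai [16]. They showed that the critical higher-point functions on $\mathbb Z^d$ are asymptotically trees of two-point functions, with the interaction near each branch point absorbed into one constant $V$. On the torus, trees no longer suffice at times of order $N^{d/2}$, because different branches start to merge. We deal with this in three steps.

1. We iterate a linear expansion for arbitrary functions of the infected set. As in [16], it rests on conditioning on one cluster and on the smallness of the interaction. It shows that the scaling limit of the total mass is a Markov process.
2. By duality, the first merging correction to the mean mass is the time-reversed three-point function of [16]. This gives the drift.
3. The self-duality of the limit then determines the noise, so no diagram with loops has to be evaluated.

### 1.2 The model

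Let $o$ be the origin, and let

$$D(x)=\frac{\mathbf 1\{0<\|x\|_\infty\le L\}}{(2L+1)^d-1},\qquad \beta=L^{-d}. \tag{1.1}$$

An infected site recovers at rate 1, and a healthy site $x$ is infected at rate $\lambda\sum_y D(x-y)$, where $y$ runs over the infected sites. We write $\eta_t$ for the infected set on $\mathbb Z^d$ started from $\{o\}$, and put

$$\tau^\lambda_t(x)=\mathbb P^\lambda(x\in\eta_t),\qquad \hat\tau^\lambda_t=\sum_x\tau^\lambda_t(x),\qquad \chi(\lambda)=\int_0^\infty\hat\tau^\lambda_t\,dt. \tag{1.2}$$

We omit the superscript of $\tau$ when $\lambda=\lambda_c$.

Let $\mathbb T=(\mathbb Z/N\mathbb Z)^d$ with $N>2L$, and set

$$n=N^{d/2},$$

so that $|\mathbb T|=n^2$. We write $\xi^S_t$ for the process on $\mathbb T$ started from $S$, and $\xi_t^x$ when $S=\{x\}$. Throughout, $\lambda_c$ is the critical value of $\mathbb Z^d$.

### 1.3 Previous results on $\mathbb Z^d$

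The following theorem collects everything we use from the lace expansion.

**Theorem 1.1 (Critical behaviour on $\mathbb Z^d$).** *Let $d>4$ and let $L$ be sufficiently large.*

*(i) [15] We have $\lambda_c=1+O(\beta)$ and $\hat\tau_t\to A=1+O(\beta)$ as $t\to\infty$. There is $K_0=K_0(d)$ such that, for all $t\geq0$,*

$$\hat\tau_t\le K_0,\qquad \sum_x|x|^2\tau_t(x)\le K_0L^2t,\qquad \|\tau_t*D\|_\infty\le \frac{K_0\beta}{(1+t)^{d/2}}. \tag{1.3}$$

*(ii) [15] There is $\Gamma\in(0,\infty)$ such that $(\lambda_c-\lambda)\chi(\lambda)\to\Gamma$ as $\lambda\uparrow\lambda_c$.*

*(iii) [16] There is $V=2+O(\beta)$ such that $t^{-1}\mathbb E^{\lambda_c}|\eta_t|^2\to A^3V$ as $t\to\infty$.*

*(iv) [14] As $t\to\infty$, $t\,\mathbb P^{\lambda_c}(\eta_t\neq\varnothing)\to 2/(AV)$.*

The bounds (1.3) are recorded in this form in [16, Section 5.1.2]. They hold there uniformly in the time discretization, and so pass to the contact process.

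### 1.4 Main results

For $a\in\mathbb R$, let $Z$ be the nonnegative solution of

$$dZ_t=\Big(\frac{Aa}{\Gamma}\,Z_t-\frac{AV}{2}\,Z_t^2\Big)dt+A\sqrt{VZ_t}\;dW_t, \tag{1.4}$$

where $W$ is a standard Brownian motion. This is the logistic Feller diffusion. It is absorbed at 0 and increasing in its initial value.

The increasing limit as $Z_0\to\infty$ is finite and continuous for $t>0$, follows (1.4), and is absorbed in finite time [20]. We call it the diffusion started from $\infty$. Moreover, $Z$ has exactly one quasi-stationary distribution on $(0,\infty)$ [4]. We denote it by $\mu_a$, and its absorption rate by $\rho_a$.

Let $B_z$ be the random subset of $\mathbb T$ that contains each site independently with probability $z/(An)$. We define

$$X_t=\frac{|\xi_{tn}|}{n}.$$

**Theorem 1.2 (Convergence to the logistic Feller diffusion).** *Let $d>4$ and $L\ge L_0(d)$. Let $\lambda=\lambda_N$ satisfy $N^{d/2}(\lambda_N-\lambda_c)\to a\in\mathbb R$. Start the process from $B_z$ with $z\in[0,\infty)$, or from $\mathbb T$, in which case put $z=\infty$. Then, for every $\varepsilon>0$, $(X_t)_{t\ge\varepsilon}$ converges weakly in the Skorokhod topology to $(Z_t)_{t\geq\varepsilon}$ with $Z_0=z$.*

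Time 0 has to be excluded. Starting from $B_z$, the rescaled mass moves from $z/A$ to $z$ on a microscopic time scale.

The process has a unique quasi-stationary distribution on the nonempty subsets of $\mathbb T$, by the Perron–Frobenius theorem. We denote it by $\mu_N$, and its absorption rate by $\rho_N$.

**Theorem 1.3 (Extinction time and quasi-stationarity).** *Let $d$, $L$ and $\lambda_N$ be as in Theorem 1.2.*

*(i) Let $\sigma_N$ be the extinction time started from $\mathbb T$. Then $N^{-d/2}\sigma_N$ converges in law, and with all its moments, to the absorption time of $Z$ started from $\infty$. In particular, at $\lambda=\lambda_c$,*

$$\mathbb E\,\sigma_N\sim\frac{\pi^{3/2}}{\sqrt2\,A^{3/2}V}\,N^{d/2}. \tag{1.5}$$

*(ii) We have $N^{d/2}\rho_N\to\rho_a$, and the law of $N^{-d/2}|S|$ under $\mu_N(dS)$ converges to $\mu_a$.*

Since $A$ and $V$ come from $\mathbb Z^d$, no new constant appears on the torus. For $A=1$ and $V=2$, the constant in (1.5) becomes the complete-graph value $(\pi/2)^{3/2}$.

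Large $L$ is used both in Theorem 1.1 and in our contraction argument. The nearest-neighbour model is not covered.

### 1.5 Organization

Section 2 reduces Theorems 1.2 and 1.3 to Propositions 2.1–2.3. Section 3 contains bounds on the two-point function of the torus. Propositions 2.1 and 2.2 are proved in Section 4, and Proposition 2.3 in Section 5.

## 2 Outline of the proof

In this section, we state three propositions and deduce the main results from them. We say that $\lambda$ is *in the window* if $|\lambda-\lambda_c|\le K/n$, where $K$ is fixed. Except in Section 3, constants may depend on $d$, $L$ and $K$. The symbol $o(1)$ refers to $N\to\infty$.

### 2.1 Graphical representation

We construct the process from Poisson recovery marks of rate 1, and Poisson arrows from $x$ to $y$ of rate $\lambda D(y-x)$. Then $\xi^S_t=\bigcup_{x\in S}\xi_t^x$. We use three standard properties.

*Duality* [21]. With $\hat\xi$ an independent copy of $\xi$,

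$$\mathbb P(\xi^S_{s+t}\cap S'=\varnothing)=\mathbb P(\xi^S_s\cap\hat\xi^{S'}_t=\varnothing). \tag{2.1}$$

*Harris' inequality* [21]. Increasing functions of $\xi^S_t$ are positively correlated.

*Factorization.* Given $(\xi^S_s)_{s\le t}$, the set $\xi^x_t\setminus\xi^S_t$ is stochastically dominated by an unconditioned copy of $\xi^x_t$. Indeed, a path from $x$ to a site outside $\xi^S_t$ avoids the space-time cluster of $S$. The recovery marks and outgoing arrows off that cluster are not affected by the conditioning. This is a continuous-time form of the Factorization Lemma used in [16].

### 2.2 The main estimates

**Proposition 2.1 (Moment bounds).** *For large $N$, $\lambda$ in the window, $0<t\le Kn$, $S\subset\mathbb T$ and $p\in\{2,4,8,\dots\}$,*

$$\mathbb E|\xi^o_t|\le C,\qquad \mathbb P(\xi^o_t\ne\varnothing)\le C/t, \tag{2.2}$$

$$\mathbb E\big||\xi^S_t|-\mathbb E|\xi^S_t|\big|^p\le C_p\,|S|\,(1+t)^{p/2}(|S|+1+t)^{p/2-1}. \tag{2.3}$$

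*Moreover, uniformly in $\lambda\le\lambda_c$ and $t\ge0$,*

$$0\le\hat\tau^\lambda_t-\mathbb E|\xi^o_t|\le Ct^2/n^2. \tag{2.4}$$

By (2.2), (2.3) and the Cauchy–Schwarz inequality,

$$\mathbb E|\xi^o_t|^k\le C(1+t)^{k-1}\qquad(k=2,3,4). \tag{2.5}$$

The next proposition carries the vertex factor over to the torus. Let

$$g_N(t)=n^{-1}\,\partial_\lambda\hat\tau^\lambda_{tn}\big|_{\lambda=\lambda_c}.$$

**Proposition 2.2 (The vertex on the torus).** *Let $n(\lambda_N-\lambda_c)\to a$ and $t\in(0,1]$. For large $N$ we have $0\le g_N(t)\le Ct$, and*

$$\mathbb E|\xi^o_{tn}|=A+a\,g_N(t)+O(t^{3/2})+o(1),\qquad \frac1n\,\mathbb E|\xi^o_{tn}|^2=A^3Vt+O(t^2)+o(1). \tag{2.6}$$

*The implied constants do not depend on $t$.*

Since $d>4$, the diffusive time $N^2$ is much smaller than $n$. We fix a time $m$ between the two and define the *effective mass* $H(S)$ by

$$m=N^{9/4},\qquad h_t(S)=\mathbb E^{\lambda_c}|\xi^S_t|,\qquad H(S)=\frac{h_m(S)}n. \tag{2.7}$$

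Adding a site to $S$ changes $H(S)$ by at most $C/n$.

**Proposition 2.3 (Loss of memory).** *The following hold uniformly for $\lambda$ in the window and $|S|,|S'|\le Kn$.*

*(i) $\mathbb P(\xi^S_m\cap S'=\varnothing)=\exp\big(-H(S)H(S')/A\big)+o(1)$.*

*(ii) For all $\delta,q>0$, $\ \mathbb P\big(\big||\xi^S_m|/n-H(S)\big|>\delta\big)=O(N^{-q})$.*

*(iii) If $r=r_N=o(n)$, then $H(\xi^S_r)-H(S)\to0$ in probability.*

We also record three consequences of Proposition 2.1. By duality,

$$\mathbb E|\xi^{B_z}_t|=n^2\,\mathbb E\Big[1-\Big(1-\frac z{An}\Big)^{|\xi^o_t|}\Big]. \tag{2.8}$$

By (2.2), one initial site changes $\mathbb E|\xi^S_t|$ by at most $C$. The Efron–Stein inequality therefore gives

$$\operatorname{Var}\Big(\mathbb E\big[|\xi^{B_z}_t|\,\big|\,B_z\big]\Big)\le Czn. \tag{2.9}$$

Combining these with (2.4), (2.5) and $\hat\tau_t\to A$, we obtain

$$h_t(B_z)/n\to z\quad\text{in probability, when } m\le t=o(n). \tag{2.10}$$

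### 2.3 The Markov property of the limit

We now begin the proof of Theorem 1.2, assuming Propositions 2.1–2.3. We call a sequence of possibly random initial sets $S_N$ *regular* if $|S_N|/n$ is tight and $H(S_N)$ converges in law. The limit is denoted by $Z_0$. By (2.10), the sets $B_z$ are regular with $Z_0=z$.

For any initial set, duality and (2.2) give

$$\mathbb EX_t\le n\,\mathbb P(\xi^o_{tn}\neq\varnothing)\le C/t\qquad(0<t\le K). \tag{2.11}$$

Hence $|\xi_{tn-m}|/n$ is tight for fixed $t>0$. Proposition 2.3(ii) and (iii) then show that, in probability and uniformly in the initial set,

$$X_t-H(\xi_{tn-m})\to0,\qquad X_t-H(\xi_{tn})\to0. \tag{2.12}$$

Let $B'_w$ be a copy of $B_w$ that is independent of everything else, and define

$$\varphi^N_t(z,w)=\mathbb P\big(\xi^{B_z}_{tn}\cap B'_w=\varnothing\big)=\mathbb E^{B_z}\big[e^{-wX_t/A}\big]+o(1).$$

This function is symmetric by duality. By (2.11), it is Lipschitz in $(z,w)$ uniformly in $N$. For $|S|\le Kn$, we use (2.1), Proposition 2.3(i) and (2.12), in this order, to get

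$$\begin{aligned}
\mathbb E^S\big[e^{-wX_t/A}\big]&=\mathbb P\big(\xi^S_m\cap\hat\xi^{B'_w}_{tn-m}=\varnothing\big)+o(1)\\
&=\mathbb E\exp\Big(-H(S)\,H\big(\hat\xi^{B'_w}_{tn-m}\big)/A\Big)+o(1)\\
&=\varphi^N_t(H(S),w)+o(1).
\end{aligned} \tag{2.13}$$

Let $G\subset\mathbb R$ be a countable additive group containing $\mathbb Q$ and any given finite set of times. Every subsequence has a further subsequence along which $\varphi^N_t\to\varphi_t$ locally uniformly, for all positive $t\in G$. Along it, the law of $X_t$ started from $B_z$ converges to a probability measure $Q_t(z,\cdot)$, with

$$\varphi_t(z,w)=\int e^{-wy/A}\,Q_t(z,dy).$$

Apply the Markov property at successive times, together with (2.12) and (2.13). For regular initial sets, the finite-dimensional distributions of $X$ at positive times in $G$ converge to those of the Markov chain with kernels $Q_t$ started from $Z_0$. Taking $B_z$ as the initial set shows that $Q_{s+t}=Q_sQ_t$.

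### 2.4 Identification of the limit

From any subsequence, we first extract a subsequence $\mathcal N$ along which $g_N(t)\to g(t)$ for all rational $t\in(0,1]$. We then choose rational $\varepsilon_l\downarrow0$ such that

$$\frac{g(\varepsilon_l)}{A\varepsilon_l}\to\gamma\in[0,\infty).$$

These choices do not depend on $a$. We first identify the limit along $\mathcal N$ in terms of $\gamma$, and then show that $\gamma=A/\Gamma$.

*The drift.* Let $Q_t$ be limiting kernels along a subsequence of $\mathcal N$. Let $z+b_t(z)$ and $v_t(z)$ be the mean and variance of $Q_t(z,\cdot)$, where $t\le1$. By (2.3) and (2.9),

$$v_t(z)\le Czt, \tag{2.14}$$

with $C$ independent of $z$. Likewise, the fourth central moment of $Q_t(z,\cdot)$ is $O(t^2)$, locally uniformly in $z$.

We expand (2.8) to second order, bound the remainder by (2.5), and insert (2.6). This gives $b_t(z)=O(t)$ and, for rational $t$,

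$$b_t(z)=\frac{a\,g(t)}{A}\,z-\frac{AV}2\,z^2t+O(t^{3/2}), \tag{2.15}$$

locally uniformly in $z$. The quadratic term is the three-point function of the dual process.

*The noise.* By Taylor's formula,

$$\varphi_t(z,w)=e^{-zw/A}\Big(1-\frac wA\,b_t(z)+\frac{w^2}{2A^2}\,v_t(z)+O(t^{3/2})\Big).$$

The left-hand side is symmetric in $z$ and $w$. Inserting (2.15), we find

$$w^2\big(v_t(z)-A^2Vzt\big)=z^2\big(v_t(w)-A^2Vwt\big)+O(t^{3/2}).$$

By (2.14), $\limsup_{t\downarrow0}|v_t(z)/t-A^2Vz|\le Cz^2/w$ for every $w>0$. Letting $w\to\infty$ gives $v_t(z)/t\to A^2Vz$ as $t\downarrow0$ through the rationals, locally uniformly in $z$.

Thus the chains with kernels $Q_{\varepsilon_l}$ and time step $\varepsilon_l$ have limiting drift $\gamma az-AVz^2/2$ and limiting variance $A^2Vz$. Their increments have fourth moment $O(\varepsilon_l^2)$. The corresponding equation has a unique solution by the Yamada–Watanabe theorem, and it does not explode. The diffusion approximation theorem [11, Section 7.4] shows that these chains converge to (1.4) with $\gamma$ in place of $A/\Gamma$.

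Now $Q_t=Q_{\varepsilon_l}^{\lfloor t/\varepsilon_l\rfloor}Q_r$ with $r<\varepsilon_l$, and $Q_r$ tends to the identity because $b_r$ and $v_r$ are $O(r)$. Hence $Q_t$ is the transition kernel of that diffusion. The finite-dimensional distributions therefore converge along all of $\mathcal N$, for every $a$ and all regular initial sets.

*The constant $\gamma$.* Take $\lambda=\lambda_c+a/n$ with $a<0$, start from $B_A$, and let $t\le1$. The error constants in this step do not depend on $a$.

By (2.8), (2.4), (2.5) and monotonicity in $\lambda$, we have $\mathbb EX_t=\hat\tau^\lambda_{tn}+O(t)+o(1)$. Also $\mathbb EX_t\to\mathbb EZ_t$, since second moments are bounded. Finally, $\mathbb EZ_t=Ae^{\gamma at}+O(t)$, because $\mathbb EZ_s^2\le C$ for $s\le1$. Hence

$$\limsup_{N\in\mathcal N}\big|\hat\tau^\lambda_{tn}-Ae^{\gamma at}\big|\le Ct. \tag{2.16}$$

The inequality $\hat\tau^\lambda_{u+t}\le\hat\tau^\lambda_u\hat\tau^\lambda_t$ gives

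$$(1-\hat\tau^\lambda_u)\,\chi(\lambda)\le\int_0^u\hat\tau^\lambda_t\,dt\le\chi(\lambda).$$

Put $u=sn/|a|$ and multiply by $|a|/n$. Let $N\to\infty$ and then $a\to-\infty$, using (2.16), bounded convergence and Theorem 1.1(ii). The result is

$$(1-Ae^{-\gamma s})\,\Gamma\le A\int_0^se^{-\gamma r}\,dr\le\Gamma\qquad(s>0).$$

Letting $s\to\infty$ shows first that $\gamma>0$, and then that $\gamma=A/\Gamma$. The limit is thus the same for all subsequences. This proves convergence of the finite-dimensional distributions for regular initial sets.

*Full occupancy.* Let $\Pi_t$ be the kernel of $Z$, and start from $\mathbb T$. By (2.11), we may pass to a subsequence along which $X_t$ has a limit law $\nu_t$ for every positive $t\in G$. By (2.12), the sets $\xi_{\varepsilon n}$ are then regular for positive $\varepsilon\in G$. So the limit after time $\varepsilon$ is $Z$ started from $\nu_\varepsilon$.

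Comparison with the initial set $B_z$ gives, in the stochastic order,

$$\Pi_t(z,\cdot)\le\nu_t=\nu_\varepsilon\Pi_{t-\varepsilon}\le\Pi_{t-\varepsilon}(\infty,\cdot).$$

Letting $z\to\infty$ and $\varepsilon\downarrow0$, we get $\nu_t=\Pi_t(\infty,\cdot)$, as required.

### 2.5 Tightness

By (2.11) and the Markov property at a small positive time, it suffices to consider deterministic initial sets with $|S_N|=O(n)$ and $H(S_N)$ convergent. Fix a time horizon $T$ and a large $R$, and let $\varsigma=\inf\{t:X_t>R\}$.

Consider the unscaled times in $n^{-3}\mathbb Z\cap[0,Tn]$. With probability $1-o(1)$, there are fewer than five jumps between any two consecutive such times. We take a union bound over these times. By (2.2) and (2.3) with large $p$, we have $\varsigma>m/n$ with probability $1-o(1)$. By Proposition 2.3(ii),

$$\sup_{m/n\le t\le\varsigma\wedge T}\big|X_t-H(\xi_{tn-m})\big|\to0\quad\text{in probability}. \tag{2.17}$$

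Proposition 2.3(iii) says that, for each $\varepsilon>0$,

$$\lim_{\delta\downarrow0}\ \limsup_{N\to\infty}\ \sup_{|S|\le(R+1)n,\ r\le\delta n}\mathbb P\big(|H(\xi^S_r)-H(S)|>\varepsilon\big)=0.$$

Apply the strong Markov property at the first time that $H$ has moved by more than $2\varepsilon$. This gives the same statement for the maximal displacement of $H$ up to time $(\delta\wedge\varsigma)n$. Hence $t\mapsto H(\xi_{(t\wedge\varsigma)n})$ satisfies Aldous' criterion. Its jumps are $O(1/n)$, so it is tight with continuous limits.

It remains to remove the stopping. If $\varsigma\le T$, then by (2.17) and equicontinuity, $H(\xi_{tn})\ge R-1$ at some point of a fixed finite grid of times, except on an event of arbitrarily small probability. By (2.12) and Section 2.4,

$$\limsup_{N\to\infty}\mathbb P(\varsigma\le T)\le\mathbb P\Big(\sup_{t\le T}Z_t\ge R-1\Big),$$

which tends to 0 as $R\to\infty$. Together with (2.17), this proves tightness of $X$ on $[\varepsilon,T]$. Theorem 1.2 follows, and it holds for all regular initial sets. ∎

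### 2.6 Proof of Theorem 1.3

(i) By (2.2) and the Markov property, for $0<\varepsilon<t$ and $\delta>0$,

$$\mathbb P(X_t>0)\le\mathbb P(X_{t-\varepsilon}\ge\delta)+C\delta/\varepsilon.$$

Every limit point of $\mathbb P(X_t>0)$ therefore lies between $\mathbb P(Z_t>0)$ and $\mathbb P(Z_{t-\varepsilon}>0)$. So the rescaled extinction time converges in law, both from $\mathbb T$ and from regular initial sets.

By monotonicity, $\mathbb P(\sigma_N>ktn)\le\mathbb P(\sigma_N>tn)^k$ for $k\in\mathbb N$. This gives uniform exponential tails, and hence convergence of all moments.

To compute the mean, put $Y_s=A^{-1/2}Z_t$ with $s=A^{3/2}Vt/2$. For $a=0$, the generator of $Y$ is $y\partial_y^2-y^2\partial_y$. Its mean absorption time from $\infty$ is

$$\int_0^\infty e^{y^2/2}\int_y^\infty\frac{e^{-u^2/2}}u\,du\,dy=\sqrt{\frac\pi2}\int_1^\infty\frac{dv}{v\sqrt{v^2-1}}=\Big(\frac\pi2\Big)^{3/2},$$

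where we substituted $u=vy$. This proves (1.5).

(ii) Let $\mathcal S=\{S:|S|\le3n,\ H(S)\in[1,2]\}$, which is nonempty for large $N$ by (2.10). By (2.12) and the convergence for regular initial sets,

$$\liminf_{N\to\infty}\ \inf_{S\in\mathcal S}\mathbb P(\xi^S_n\in\mathcal S)\ge\inf_{z\in[1,2]}\Pi_1\big(z,(1,2)\big)>0.$$

Iterating this bound shows that $n\rho_N$ is bounded.

On nonempty sets, $\mu_N=e^{n\rho_N}\,\mathbb P^{\mu_N}(\xi_n\in\cdot)$. By (2.11) and (2.12), $|S|/n$ is therefore tight under $\mu_N$, and $H(S)-|S|/n\to0$ in probability. Pass to a subsequence along which $n\rho_N\to\rho$ and the law of $|S|/n$ converges to some $\mu$.

By the proof of (i), the absorption time of $Z$ started from $\mu$ is exponential with rate $\rho$. In particular, $\mu(\{0\})=0$. Moreover, $\mu\Pi_tf=e^{-\rho t}\mu(f)$ for bounded continuous $f$ with $f(0)=0$. So $\mu$ is quasi-stationary for $Z$, and uniqueness gives $(\mu,\rho)=(\mu_a,\rho_a)$. ∎

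## 3 Bounds on the two-point function

In this section, we compare the torus with $\mathbb Z^d$ and show that its critical two-point function is roughly uniform after time $N^2$. Here $C$ and $c$ depend only on $d$. We take $L$ large and then $N$ large depending on $L$. We write $f^{\rm per}(x)=\sum_{u\in\mathbb Z^d}f(x+Nu)$.

### 3.1 Bounds on $\mathbb Z^d$

The Markov property and comparison with branching random walk give

$$\tau_{s+t}\le\tau_s*\tau_t,\qquad \tau_t\le e^{-t}\sum_{j\ge0}\frac{(\lambda_ct)^j}{j!}D^{*j}. \tag{3.1}$$

Decomposing a path at its last arrow and using (1.3), we get

$$\tau_t(x)\le e^{-t}\delta_{o,x}+\lambda_c\int_0^te^{-(t-s)}(\tau_s*D)(x)\,ds\le e^{-t}\delta_{o,x}+\frac{C\beta}{(1+t)^{d/2}}. \tag{3.2}$$

For $w\neq o$, let $p_s(w)=\sum_y\mathbb P^\lambda(y,y+w\in\eta_s)$. Paths to two distinct sites can be chosen to separate at an arrow and to be disjoint afterwards. This yields the tree-graph bound (see [16]), which for $\lambda\le\lambda_c$ reads

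$$p_s(w)\le2\lambda_cK_0\int_0^s(\tau_r*\tau_r*D)(w)\,dr. \tag{3.3}$$

**Lemma 3.1 (Almost multiplicativity).** *For all $t\geq0$, we have $1\le\hat\tau_t\le\bar\tau:=\sup_s\hat\tau_s\le1+C\beta$. Consequently,*

$$\|\tau_{t_1+\dots+t_j}-\tau_{t_1}*\dots*\tau_{t_j}\|_1\le\bar\tau^j-1. \tag{3.4}$$

*Proof.* If $\hat\tau_t<1$ for some $t$, then (3.1) forces exponential decay, contradicting $\hat\tau_t\to A>0$.

Let $I_x$ be the number of sites $y$ such that $(o,0)$ is connected to $(y,s)$ and $(y,s)$ to $(x,s+t)$. Then

$$\hat\tau_s\hat\tau_t-\hat\tau_{s+t}=\sum_x\mathbb E\big[I_x-\mathbf 1\{I_x>0\}\big]\le\sum_x\mathbb E[I_x(I_x-1)]=\sum_{w\neq o}p_s(w)p_t(w).$$

By (3.3) and (1.3), the right-hand side is at most

$$C\beta\int_0^\infty\!\!\int_0^\infty(1+r\vee r')^{-d/2}\,dr\,dr'\le C\beta,$$

since $d>4$. Thus $\bar\tau^2\le\bar\tau+C\beta$, which gives the upper bound. Finally, (3.4) follows from (3.1) by comparing total masses. ∎

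**Lemma 3.2 (Sums over periods).** *For $t\ge N^2/L^2$ and $r\ge0$,*

$$\|\tau^{\rm per}_t\|_\infty\le \frac C{n^2},\qquad \sum_{u\neq o}(\tau_r*\tau_r*D*D)(Nu)\le\frac C{n^2}. \tag{3.5}$$

*Proof.* Let $q=d+1$. We first claim that

$$\sum_x|x|^q\tau_t(x)\le C\big(L^2(1+t)\big)^{q/2}. \tag{3.6}$$

Spatial moment bounds of this kind are due to Sakai and Slade [25]. We give a short argument because we need the dependence on $L$.

Let $M(t)=(L^2t)^{-q/2}\sum_x|x|^q\tau_t(x)$. By (3.1), (1.3) and Rosenthal's inequality for $j$ independent symmetric summands,

$$M(t)\le C\bar\tau^j\big(1+j^{1-q/2}M(t/j)\big).$$

Choose $j=j(d)$ with $Cj^{1-q/2}\le1/4$, and then $L$ so large that $\bar\tau^j\le2$. Then $M(t)\le2C+M(t/j)/2$. On $[1,j]$, the second bound in (3.1) bounds $M$ by a constant depending only on $d$. It also gives (3.6) directly for $t\le1$. This proves the claim.

For $f\ge0$, we have $(f*f)(x)\le2\|f\|_\infty\sum_{|y|\ge|x|/2}f(y)$. With $f=\tau_r*D$, the bounds (1.3) and (3.6) give

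$$(f*f)(x)\le\frac{C\beta}{(1+r)^{d/2}}\Big(1+\frac{|x|}{L\sqrt{1+r}}\Big)^{-d-1}. \tag{3.7}$$

By (3.2), the same holds for $f=\tau_r$ with $r=N^2/(2L^2)$ and $N$ large. Hence

$$\tau_{N^2/L^2}(x)\le CN^{-d}(1+|x|/N)^{-d-1}.$$

This proves the first bound in (3.5) at $t=N^2/L^2$, and (3.1) extends it to larger $t$. The second bound follows from the first when $r\ge N^2/L^2$, and from (3.7) otherwise. ∎

### 3.2 Comparison with the torus

We use the covering coupling of [1, 13]. On the graphical representation of $\eta$, define $\zeta_t$ by $\zeta_0=\{o\}$ and the usual rules, with one change: an arrow into $z$ is ignored if $\zeta$ already contains a site congruent to $z$ modulo $N$. Then $\zeta_t\subset\eta_t$, the projection to $\mathbb T$ is injective on $\zeta_t$, and the projected process has the law of $\xi^o$.

**Lemma 3.3 (Mass lost by wrapping).** *For $\lambda\le\lambda_c$ and $t\ge0$, we have $\mathbb E(|\eta_t|-|\zeta_t|)\le Ct^2/n^2$.*

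*Proof.* Let $k_t(S)$ be the expected size at time $t$ of the process on $\mathbb Z^d$ started from a finite set $S$. By additivity, adding a site increases $k_t$ by at most $\bar\tau$.

The function $s\mapsto\mathbb E\,k_{t-s}(\zeta_s)$ goes from $\mathbb E|\eta_t|$ to $\mathbb E|\zeta_t|$. Only the ignored arrows contribute to its derivative. Such an arrow goes from some $y\in\zeta_s$ to some $z\notin\zeta_s$, where $z+Nu\in\zeta_s$ for some $u\ne o$. Since $N>2L$, we have $z+Nu\neq y$. By (3.3) and (3.5),

$$\mathbb E(|\eta_t|-|\zeta_t|)\le\lambda_c\bar\tau\int_0^t\sum_{u\neq o}\sum_xD(x)\,p_s(x+Nu)\,ds\le\frac{Ct^2}{n^2}.\qquad∎$$

Let $\tau^{\mathbb T}_t(x)=\mathbb P^{\lambda_c}(x\in\xi^o_t)$ and $\ell_t=h_t(\{o\})$.

**Lemma 3.4 (Rough equidistribution).** *Let $\kappa=1/100$. For $L\ge L_0(d)$ and large $N$, we have $|\ell_t-1|\le\kappa$ for $0\le t\le m$, and*

$$\|\tau^{\mathbb T}_t\|_\infty\le\frac C{n^2},\qquad\sum_{x\in\mathbb T}\big|\tau^{\mathbb T}_t(x)-n^{-2}\big|\le\kappa\qquad(N^2\le t\le m). \tag{3.8}$$

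*Proof.* The coupling gives $\tau^{\mathbb T}_t\le\tau^{\rm per}_t$. By Lemma 3.3, the $\ell^1$ distance between the two is at most $Cm^2/n^2=o(1)$. In view of Lemmas 3.1 and 3.2, it only remains to show that $\tau_t^{\rm per}$ is close to uniform.

Let $f_r(k)=\sum_x\cos(k\cdot x)\tau_r(x)$. We claim that for every nonzero $k\in[-\pi,\pi]^d$ there is $r\le1\vee(L|k|)^{-2}$ such that

$$|f_r(k)|\le1-c. \tag{3.9}$$

For $r\ge1$, (3.2) shows that a ball of radius $cL\sqrt r$ has $\tau_r$-mass at most $1/2$. Hence $\sum_x|x|^2\tau_r(x)\ge cL^2r$.

If $L^2|k|^2\le\varepsilon$, take $r=\varepsilon/(L|k|)^2$. Taylor's formula, lattice symmetry and (3.6) give

$$1-C\varepsilon\le f_r(k)\le\bar\tau-c\varepsilon+C\varepsilon^2.$$

This proves (3.9) for such $k$, once $\varepsilon=\varepsilon(d)$ is small and $L$ is large.

If $L^2|k|^2>\varepsilon$, take $r=1$. The two sides of the second bound in (3.1) then differ by $O(\beta)$ in $\ell^1$. So $|f_1(k)|\le e^{\lambda_c\hat D(k)-1}+C\beta$, where $\hat D$ is the Fourier transform of $D$. Now (3.9) follows from the standard bound $1-\hat D(k)\ge c\,(1\wedge L^2|k|^2)$.

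Let $k$ be a nonzero frequency of $\mathbb T$, so that $|k|\ge2\pi/N$. For $t\ge N^2$ and $j\le L^2/2$ we have $jr\le t/2$. Hence (3.4) and (3.9) give

$$|f_{t/2}(k)|\le\delta:=\bar\tau(1-c)^j+\bar\tau^{j+1}-1.$$

By the Cauchy–Schwarz inequality, Parseval's identity and (3.5),

$$\big\|(\tau_{t/2}*\tau_{t/2})^{\rm per}-\hat\tau_{t/2}^2\,n^{-2}\big\|_1^2\le\sum_{k\ne0}f_{t/2}(k)^4\le\delta^2n^2\|\tau_{t/2}^{\rm per}\|_2^2\le C\delta^2.$$

Using (3.4) once more, we get $\|\tau^{\rm per}_t-n^{-2}\|_1\le C(\delta+\beta)$. This is less than $\kappa/2$ if we choose first $j$ and then $L$ large. ∎

## 4 Bounds in the scaling window

In this section, we prove Propositions 2.1 and 2.2. Throughout, $\lambda$ is in the window and unscaled times are at most $Kn$.

### 4.1 Proof of Proposition 2.1

The bound (2.4) is Lemma 3.3.

For $\lambda>\lambda_c$, differentiate $s\mapsto\mathbb E^\lambda k_{t-s}(\eta_s)$, where $k$ is as in the proof of Lemma 3.3 but is taken at $\lambda_c$. This gives

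$$\hat\tau^\lambda_t\le\bar\tau+\bar\tau(\lambda-\lambda_c)\int_0^t\hat\tau^\lambda_s\,ds.$$

By Gronwall's inequality and the coupling, $\mathbb E|\xi^o_t|\le\hat\tau^\lambda_t\le C$.

It follows that the martingale $s\mapsto\mathbb E\big[|\xi^S_t|\,\big|\,\xi^S_s\big]$ has jumps bounded by $C$. It is purely discontinuous and jumps at rate at most $(1+\lambda)|\xi^S_s|$. The Burkholder–Rosenthal inequality gives

$$\mathbb E\big||\xi^S_t|-\mathbb E|\xi^S_t|\big|^p\le C_p\,t^{p/2}\sup_{s\le t}\mathbb E|\xi^S_s|^{p/2}+C_p\,t\,|S|.$$

We now use induction on $p=2,4,8,\dots$. The bound

$$\mathbb E|\xi^S_s|^{q}\le C|S|(|S|+1+s)^{q-1}$$

holds for $q=1$. If it holds for $q=p/2$, we obtain (2.3), which in turn gives it for $q=p$. The same argument applies on $\mathbb Z^d$, so (2.5) also holds for $\eta$.

For the survival probability we differentiate in $\lambda$, in the spirit of the entropy bounds of [5]. Start from a finite set $S$, on $\mathbb T$ or on $\mathbb Z^d$. Let $\mathcal A$ be the number of arrows that leave infected sites up to time $t$, and let $\mathcal O$ be the time integral of the number of infected sites. Put $\mathcal M=\mathcal A-\lambda\mathcal O$.

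The likelihood of the marks on the cluster depends on $\lambda$ through the factor $\lambda^{\mathcal A}e^{-\lambda\mathcal O}$. So for any function $F$ of these marks that is bounded by a polynomial in $\mathcal A$,

$$\partial_\lambda\mathbb EF=\lambda^{-1}\mathbb E[F\mathcal M],\qquad\partial^2_\lambda\mathbb EF=\lambda^{-2}\mathbb E\big[F(\mathcal M^2-\mathcal A)\big]. \tag{4.1}$$

Domination by a Yule process justifies the differentiation. Since $\mathbb E\mathcal M=0$ and $\mathbb E\mathcal M^2=\lambda\mathbb E\mathcal O\le Ct|S|$,

$$|\partial_\lambda\mathbb EF|\le C\sqrt{t\,|S|\operatorname{Var}F}. \tag{4.2}$$

Let $\theta^\lambda_t=\mathbb P^\lambda(\eta_t\neq\varnothing)$. Then (4.2) gives $\big|\partial_\lambda\sqrt{\theta_t^\lambda}\big|\le C\sqrt t$. By Theorem 1.1(iv),

$$\mathbb P(\xi^o_t\ne\varnothing)\le\theta^\lambda_t\le2\theta^{\lambda_c}_t+Ct/n^2\le C/t.\qquad∎$$

### 4.2 Proof of Proposition 2.2

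Assume $tn\ge1$. Write $\eta=\eta_{tn}$, $\zeta=\zeta_{tn}$ and $F=|\eta|-|\zeta|$. Monotonicity and (4.2) give $0\le g_N(t)\le Ct$.

At $\lambda_c$, Lemma 3.3 gives $\mathbb EF\le Ct^2$. Therefore

$$\mathbb EF^2\le\mathbb E\big(|\eta|^2-|\zeta|^2\big)\le2\,\mathbb E\big[|\eta|F\big]\le2(\mathbb EF)^{1/2}\big(\mathbb E|\eta|^3\big)^{1/2}\le Ct^2n.$$

By (4.2) and $\mathbb E|\eta|^4\le C(tn)^3$, both $\mathbb EF^2$ and $\mathbb E|\zeta|^2$ vary by at most $Ct^2n$ across the window. With Theorem 1.1(iii), this proves the second statement in (2.6).

It also shows that $\mathbb EF^2\le Ct^2n$ throughout the window. Another application of (4.2) then gives

$$\mathbb E^\lambda F\le Ct^2+\frac Cn\sqrt{tn\cdot t^2n}\le Ct^{3/2}. \tag{4.3}$$

Finally, the Burkholder–Rosenthal inequality gives

$$\mathbb E\mathcal M^4+\mathbb E\mathcal A^2\le C\,\mathbb E[\mathcal O^2+\mathcal O]\le C(tn)^3.$$

By (4.1) and the Cauchy–Schwarz inequality, $|\partial_\lambda^2\hat\tau^\lambda_{tn}|\le C(tn)^2$. Taylor's formula now yields

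$$\hat\tau^{\lambda_N}_{tn}=A+a\,g_N(t)+O(t^2)+o(1).$$

Together with (4.3), this proves the first statement in (2.6). ∎

## 5 Linear expansion and loss of memory

In this section, we prove Proposition 2.3. Lemma 3.4 gives equidistribution only up to the fixed error $\kappa$. In Sections 5.1 and 5.2, we turn that error into a contraction factor. In Section 5.3, we pass from small sets to sets of size $n$. We work at $\lambda_c$ until Section 5.4.

### 5.1 The linear expansion

For a function $\phi$ of subsets of $\mathbb T$, let $P_s\phi(U)=\mathbb E\phi(\xi^U_s)$. Note that $P_sh_t=h_{t+s}$. We measure the overlap between the clusters of different initial sites by

$$e_s(U)=\mathbb E\Big[\sum_{x\in U}|\xi^x_s|-|\xi^U_s|\Big]=\ell_s|U|-h_s(U).$$

By Lemma 3.4, for $s+r\le m$,

$$0\le e_s(U)\le2|U|,\qquad P_re_s(\{x\})=\ell_s\ell_r-\ell_{s+r}\le4\kappa. \tag{5.1}$$

By Proposition 2.1, for $1\le s\le m$,

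$$\mathbb E|\xi^U_s|^2\le C\big(|U|^2+|U|s\big). \tag{5.2}$$

For $U\neq\varnothing$, let $\Omega_s(U)$ be the event that $\xi^U_s=\xi^x_s$ for some $x\in U$.

**Lemma 5.1 (A single ancestor).** *For $0<s\le m$,*

$$\mathbb E\big[|\xi^U_s|\,;\,\Omega_s(U)^c\big]\le C|U|^2/s.$$

*Proof.* Fix $x\in U$. On $\Omega_s(U)^c$ there is $x'\in U$ with $\xi^{x'}_s\setminus\xi^x_s\neq\varnothing$. By factorization and (2.2), this has probability at most $C|U|/s$ given the process $\xi^x$. Hence $\mathbb E[|\xi^x_s|;\Omega_s(U)^c]\le C|U|/s$, and we sum over $x$. ∎

**Lemma 5.2 (Linear expansion).** *Suppose that $|\psi(U)|\le\Delta|U|+|U|^2/M$ for all $U$. Then, for $1\le s\le m$,*

$$\Big|P_s\psi(U)-\sum_{x\in U}P_s\psi(\{x\})\Big|\le\Delta\,e_s(U)+C\Delta\frac{|U|^2}s+C\,\frac{|U|^2+|U|s}M.$$

*Proof.* On $\Omega_s(U)$, the term $\psi(\xi^U_s)$ cancels one of the terms $\psi(\xi^x_s)$. Off this event, we use the triangle inequality. In both cases,

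$$\Big|\psi(\xi^U_s)-\sum_{x\in U}\psi(\xi^x_s)\Big|\le\Delta\Big(\sum_{x\in U}|\xi^x_s|-|\xi^U_s|\Big)+2\Delta|\xi^U_s|\mathbf 1_{\Omega_s(U)^c}+\frac1M\Big(|\xi^U_s|^2+\sum_{x\in U}|\xi^x_s|^2\Big).$$

Take expectations and apply Lemma 5.1 and (5.2). ∎

### 5.2 Iteration of the expansion

The interaction term $\Delta e_s(U)$ is proportional to the size $\Delta$ of the function being expanded. This is what allows us to iterate.

**Lemma 5.3 (Contraction).** *Fix $\Delta_0<\infty$. Let $N^2\le r\le s\le M$ and $t\geq0$, with $t+s+2r\le m$, and put $\epsilon=s/M+r/s$. Suppose that $\Delta\le\Delta_0$ and*

$$|\phi(U)|\le\Delta|U|+|U|^2/M\qquad(U\subset\mathbb T).$$

*Then there is $c\in\mathbb R$, with $|c|\le2\Delta+C\epsilon$, such that*

$$\big|P_{s+2r}(\phi-c\,h_t)(U)\big|\le\Big(\frac\Delta2+C\epsilon\Big)|U|+C\,\frac{|U|^2}r\qquad(U\subset\mathbb T).$$

*Proof.* Choose $c$ so that, with $\psi=\phi-ch_t$, the function $f(x)=P_s\psi(\{x\})$ sums to zero over $\mathbb T$. By (5.2),

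$$|c|\le\frac{\Delta\ell_s+Cs/M}{\ell_{t+s}}.$$

Since $h_t(U)\le\ell_t|U|$, Lemma 3.4 shows that $|\psi(U)|\le\Delta'|U|+|U|^2/M$ with $\Delta'=3\Delta+C\epsilon$. For $s'\in\{s,s+r\}$, Lemma 5.2 gives

$$\Big|P_{s'}\psi(U)-\sum_{x\in U}P_{s'}\psi(\{x\})\Big|\le\Delta'e_{s'}(U)+C\epsilon|U|+C\,\frac{|U|^2}s. \tag{5.3}$$

We first treat single sites. We have $\|f\|_\infty\le2\Delta'+C\epsilon$. As $f$ sums to zero, (3.8) gives

$$\Big|\sum_y\tau^{\mathbb T}_r(y-x)f(y)\Big|\le\kappa\|f\|_\infty.$$

Apply (5.3) with $s'=s$ and $U=\xi^x_r$, and take expectations. By (5.1) and (5.2),

$$|P_{s+r}\psi(\{x\})|\le\kappa\|f\|_\infty+4\kappa\Delta'+C\epsilon\le6\kappa\Delta'+C\epsilon.$$

Inserting this into (5.3) with $s'=s+r$ gives, for general $U$,

$$|P_{s+r}\psi(U)|\le(6\kappa\Delta'+C\epsilon)|U|+\Delta'e_{s+r}(U)+C\,\frac{|U|^2}s. \tag{5.4}$$

We now apply $P_r$ once more. On $\Omega_r(U)$, we have $e_{s+r}(\xi^U_r)\le\sum_{x\in U}e_{s+r}(\xi^x_r)$. So (5.1) and Lemma 5.1 give

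$$P_re_{s+r}(U)\le4\kappa|U|+C|U|^2/r.$$

Using also $\mathbb E|\xi^U_r|\le2|U|$ and (5.2), we deduce from (5.4) that

$$|P_{s+2r}\psi(U)|\le(16\kappa\Delta'+C\epsilon)|U|+C|U|^2/r.$$

Since $48\kappa<1/2$, this proves the lemma. ∎

Fix $S'$ with $|S'|\le Kn$, and define

$$u_t(U)=n\,\mathbb P(\xi^U_t\cap S'\ne\varnothing).$$

Then $P_su_t=u_{t+s}$. By (3.8), there is $\Delta_0=\Delta_0(K)$ such that

$$u_t(U)\le\Delta_0|U|\qquad(N^2\le t\le m). \tag{5.5}$$

**Lemma 5.4 (Hitting probabilities of small sets).** *Fix $J\in\mathbb N$. Let $m'=m-N^2$ and $R=N^{1/(8J+4)}$. For large $N$, there is $c=c(S')$ with $|c|\le5\Delta_0$ such that*

$$|u_{m'}(U)-c\,h_{m'}(U)|\le\big(2^{-J}\Delta_0+o(1)\big)|U|+\frac{C|U|^2}{RN^2}\qquad(U\subset\mathbb T),$$

*uniformly in $S'$.*

*Proof.* For $1\le j\le J$, put $s_j=mR^{-(2j-1)}$ and $r_j=mR^{-2j}$, so that $r_J=RN^2$. Let $t_0=m'-\sum_j(s_j+2r_j)$, which is at least $m/2$ for large $N$.

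By (5.5), $\phi=u_{t_0}$ satisfies the hypothesis of Lemma 5.3 with $\Delta=\Delta_0$ and $M=m$. Apply that lemma $J$ times. At step $j$, use $(s,r)=(s_j,r_j)$, and let $t$ be $t_0$ plus the time used in the earlier steps. For $j\geq2$, take $M=r_{j-1}/C$.

Then $\epsilon=O(1/R)$ at every step, and each step produces a function of the form $u_t-ch_t$. The successive corrections to $c$ have total size at most $4\Delta_0+o(1)$. ∎

### 5.3 Proof of Proposition 2.3(i) at $\lambda_c$

We may assume $K\ge2$. Order the sites of $S$, and split $\xi^S_{N^2}$ into the disjoint families

$$F_x=\xi^x_{N^2}\setminus\bigcup_{x'<x}\xi^{x'}_{N^2}\qquad(x\in S).$$

By (5.2), factorization and (3.8),

$$\mathbb E\sum_x|F_x|\le Cn,\qquad\mathbb E\sum_x|F_x|^2\le CnN^2,\qquad\sum_{x<x'}\mathbb P(y\in F_x,\,y'\in F_{x'})\le\frac C{n^2}, \tag{5.6}$$

where the last bound holds for all $y,y'\in\mathbb T$.

*The families hit $S'$ almost independently.* Condition on the families, and let $\hat\xi=\hat\xi^{S'}_{m'}$ be independent of them. By (2.1), we need the probability that $\hat\xi$ misses every $F_x$. Put

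$$q_x=\mathbb P(\hat\xi\cap F_x\neq\varnothing\mid F_x)=u_{m'}(F_x)/n.$$

For any set $F$, both $\mathbf 1\{\hat\xi\cap F\neq\varnothing\}$ and $|\hat\xi\cap F|-\mathbf 1\{\hat\xi\cap F\neq\varnothing\}$ are increasing in $\hat\xi$. As in Newman's inequality [24], Harris' inequality therefore gives

$$0\le\operatorname{Cov}\big(\mathbf 1\{\hat\xi\cap F=\varnothing\},\mathbf 1\{\hat\xi\cap F'=\varnothing\}\big)\le\operatorname{Cov}\big(|\hat\xi\cap F|,|\hat\xi\cap F'|\big).$$

We add the families one at a time. The conditional probability of missing all of them then differs from $\prod_x(1-q_x)$ by at most

$$\sum_{x<x'}\ \sum_{y\in F_x,\ y'\in F_{x'}}\operatorname{Cov}\big(\mathbf 1\{y\in\hat\xi\},\mathbf 1\{y'\in\hat\xi\}\big).$$

All these covariances are nonnegative. By (5.6) and (2.3), the expectation of this sum is at most $Cn^{-2}\operatorname{Var}|\hat\xi|\le Cm/n$. Also $\mathbb E\sum_xq_x^2\le CN^2/n$, by (5.5) and (5.6). Hence

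$$\mathbb P(\xi^S_m\cap S'=\varnothing)=\mathbb E\exp\Big(-\sum_xq_x\Big)+o(1). \tag{5.7}$$

*The exponent is almost deterministic.* By Lemma 5.4 and (5.6),

$$\mathbb E\Big|\sum_xq_x-\frac cn\sum_xh_{m'}(F_x)\Big|\le C2^{-J}+o(1).$$

By inclusion–exclusion and duality,

$$0\le\sum_xh_{m'}(F_x)-h_{m'}(\xi^S_{N^2})\le\sum_{x<x'}\ \sum_{y\in F_x,\ y'\in F_{x'}}\ \sum_{z\in\mathbb T}\mathbb P\big(y,y'\in\hat\xi^z_{m'}\big).$$

By (5.6), the expectation of the right-hand side is at most $C\,\mathbb E|\xi^o_{m'}|^2\le Cm=o(n)$.

Finally, $h_{m'}(\xi^S_{N^2})$ is a conditional expectation of $|\xi^S_m|$. It therefore has mean $nH(S)$ and variance at most $Cmn=o(n^2)$. Substituting these three estimates into (5.7) gives

$$\mathbb P(\xi^S_m\cap S'=\varnothing)=e^{-c(S')H(S)}+O(2^{-J})+o(1), \tag{5.8}$$

uniformly in $|S|,|S'|\le Kn$, with an implied constant that does not depend on $J$.

*The value of $c(S')$.* Average (5.8) over $S=B_A$, which has density $1/n$. By (2.10), the main term on the right becomes $e^{-Ac(S')}+o(1)$. By duality and (2.3), the left-hand side becomes

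$$\mathbb E(1-1/n)^{|\xi_m^{S'}|}=e^{-H(S')}+o(1).$$

Both exponents are bounded, so $c(S')=H(S')/A+O(2^{-J})+o(1)$. Insert this into (5.8), and let $N\to\infty$ and then $J\to\infty$. ∎

### 5.4 Completion of the proof of Proposition 2.3

We next prove (iii) at $\lambda_c$. Let $r=o(n)$. By (2.3), both $|\xi^S_{m+r}|/n$ and its conditional expectation $H(\xi^S_r)$ are within $o(1)$ of $h_{m+r}(S)/n$ in probability. In particular, (2.10) gives $H(\hat\xi^{B_A}_r)\to A$.

Since $|\hat\xi_r^{B_A}|/n$ is tight, (2.1) and part (i) give

$$e^{-h_{m+r}(S)/n}+o(1)=\mathbb P\big(\xi^S_{m+r}\cap B_A=\varnothing\big)=\mathbb P\big(\xi^S_m\cap\hat\xi^{B_A}_r=\varnothing\big)=e^{-H(S)}+o(1).$$

The exponents are bounded, so $h_{m+r}(S)/n=H(S)+o(1)$. This proves (iii) at $\lambda_c$.

Now let $\lambda$ be in the window, and let $|S|\le Kn$. By (4.2), the probability of any event determined by $\xi^S$ up to a time $t=o(n)$ differs from its value at $\lambda_c$ by at most $C\sqrt{t/n}=o(1)$. This extends (i) and (iii) to the whole window.

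By (4.2) and (2.3), we also have $\big|\mathbb E^\lambda|\xi^S_m|-nH(S)\big|\le Cm$. Markov's inequality and (2.3) then bound the probability in (ii) by $C_{p,\delta}(m/n)^{p/2}$, for every $p\in\{2,4,8,\dots\}$. Since $m/n\le N^{-1/4}$, this proves (ii). The proofs of Proposition 2.3 and of Theorems 1.2 and 1.3 are now complete. ∎
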